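\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Curvature of the limit shape in non-isotropic continuous first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be any norm on $\R^d$, $d\ge2$. Put an $N$-ball of diameter $\eps^{1/d}$ at each point of a unit Poisson process, and charge a path for its $N$-length outside the balls. We prove that the limit shape of this model, whenever it is bounded, has a boundary of class $C^{1,1}$. No regularity of $N$ is needed: an arbitrarily small density of balls rounds every corner of the unit ball and leaves a bounded curvature. As a consequence, the Gauss curvature is finite and positive on a set of directions of positive measure, which carries almost every normal. We then find the first-order behavior of the Hessian of the time constant as $\eps\to0$, for smooth strictly convex norms and for the $p$-norms, $1\le p<\infty$. For $p=1$ it is
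$$-c_d\,\eps^{1/d}\,\nabla^2|x_1\cdots x_d|^{1/d}.$$
For all these $p$-norms, the proportion of directions of finite and positive curvature tends to $1$.
\end{abstract}

\section{Introduction}

\subsection{Main results}

\paragraph{Boolean model.} Fix $d\ge2$ and a norm $N$ on $\R^d$, with closed balls $B(x,r)$. Let $\Xi$ be a Poisson point process of unit intensity on $\R^d$. For $\eps>0$, set
$$\delta=\eps^{1/d}\qquad\text{and}\qquad\Sigma=\bigcup_{x\in\Xi}B(x,\delta/2).$$

\paragraph{Continuous first-passage percolation.} The time of a polygonal line is the $N$-length of its part outside $\Sigma$, and $T(a,b)$ is the infimum of the times of the lines joining $a$ to $b$. Subadditivity provides a seminorm $\mu_\eps\le N$, the \emph{time constant}, such that
$$T(0,sx)/s\longrightarrow\mu_\eps(x)\qquad\text{a.s. and in $L^1$ as }s\to\infty .$$
The \emph{limit shape} is $\mathcal B_\eps=\{\mu_\eps\le1\}$. It is bounded exactly when $\mu_\eps$ is a norm, which holds for small $\eps$ \cite[Section 5.1]{BGT}.

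\paragraph{Dependence on the direction.} For the Euclidean norm, $\mathcal B_\eps$ is a ball by isotropy. For other norms, Basdevant, Gou\'er\'e and Th\'eret \cite{BGT}, who write $\tilde\mu_{N,\eps}$ for $\mu_\eps$, estimated $N(x)-\mu_\eps(x)$ as $\eps\to0$. Its order depends on whether $x$ points to a corner, a flat face or a curved part of $B(0,1)$. We ask what becomes of these features in $\mathcal B_\eps$ itself.

\paragraph{Main results.} Our first result has no smallness assumption on $\eps$ and no assumption on $N$. We write $|x|$ for the Euclidean norm.

\begin{theorem}\label{t:main}
Let $N$ be any norm on $\R^d$, and let $\eps>0$ be such that $\mu_\eps$ is a norm. Then $\mu_\eps$ is differentiable on $\R^d\setminus\{0\}$, and there is $C=C(N,\eps)$ such that for all $x\ne0$ and all $y$,
\begin{equation}\label{e:main}
0\le\mu_\eps(x+y)-\mu_\eps(x)-\nabla\mu_\eps(x)\cdot y\le C\,\frac{|y|^2}{|x|}.
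\end{equation}
The gradient $\nabla\mu_\eps$ is Lipschitz on $\Sp$, and $\partial\mathcal B_\eps$ is a hypersurface of class $C^{1,1}$.
\end{theorem}

In particular $\mathcal B_\eps$ is never a polytope, and the Hessian $\nabla^2\mu_\eps$ exists almost everywhere and has no singular part. Let $\mathcal G_\eps$ be the set of $u\in\Sp$ at which $\nabla\mu_\eps$ is differentiable and $\nabla^2\mu_\eps(u)$ has rank $d-1$. These are the directions in which all the principal curvatures of $\partial\mathcal B_\eps$ are finite and positive. The next result shows that the exponent $2$ in \eqref{e:main} is optimal.

\begin{theorem}\label{t:curved}
Under the assumptions of Theorem \ref{t:main}, $\mathcal G_\eps$ has positive measure in $\Sp$. Almost every unit vector is the outer normal of $\mathcal B_\eps$ at a point whose direction lies in $\mathcal G_\eps$. For $u\in\mathcal G_\eps$ there is $c_u>0$ such that, for all small $w\perp u$,
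$$c_u|w|^2\le\mu_\eps(u+w)-\mu_\eps(u)-\nabla\mu_\eps(u)\cdot w\le C|w|^2 .$$
\end{theorem}

For small $\eps$ we can compute the curvature. Let $\Omega=\{x\in\R^d: x_1\cdots x_d\ne0\}$.

\begin{theorem}\label{t:dilute}
The following limits hold as $\eps\to0$.
\begin{itemize}
\item[(i)] If $B(0,1)$ is strictly convex and $N$ is $C^2$ away from $0$, then $\nabla^2\mu_\eps\to\nabla^2N$ in $L^1_{\rm loc}(\R^d\setminus\{0\})$.
\item[(ii)] If $N=\|\cdot\|_p$ with $1<p<\infty$, then $\nabla^2\mu_\eps\to\nabla^2N$ in $L^1_{\rm loc}(\Omega)$.
\item[(iii)] If $N=\|\cdot\|_1$, there is $c_d\in(0,\infty)$ such that
$$\eps^{-1/d}\,\nabla^2\mu_\eps\longrightarrow-c_d\,\nabla^2|x_1\cdots x_d|^{1/d}\qquad\text{in }L^1_{\rm loc}(\Omega).$$
\end{itemize}
The measure of $\Sp\setminus\mathcal G_\eps$ tends to $0$ in cases (ii) and (iii), and also in case (i) if $\nabla^2N$ has rank $d-1$ almost everywhere.
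\end{theorem}

The unit ball of the $1$-norm consists of flat faces and corners. In case (iii), the randomness both removes the corners and bends the faces, with an explicit curvature of order $\eps^{1/d}$.

\begin{remark}
One expects $\mathcal B_\eps$ to be uniformly curved. We prove the upper bound on the curvature in every direction, but the lower bound only on $\mathcal G_\eps$. We do not prove strict convexity. Theorem \ref{t:dilute} does not treat $p=\infty$, and none of the proofs applies to $\Z^d$.
\end{remark}

\subsection{Background and motivation}

\paragraph{First-passage percolation on $\Z^d$.} Regularity and curvature of the limit shape are among the central questions of the subject \cite{ADH}. Since the work of Newman and Piza \cite{NP}, quadratic bounds such as those of Theorem \ref{t:curved} have been standard hypotheses in the study of fluctuations and geodesics. There has been recent progress in the plane. The preprint \cite{OAI} claims differentiability for Gamma weights and strict convexity for exponential weights on $\Z^2$. Its method gives differentiability for the corner growth model \cite{JRS}. Spece \cite{Sp} discusses an unrefereed draft which would give uniform curvature on $\Z^2$. We know of no result of this kind for $d\ge3$.

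\paragraph{Continuous models.} Bakhtin and Dow \cite{BD} proved differentiability in every dimension for Riemannian and broken-line models. Their idea, which is also our starting point, is to shear a geodesic together with its environment. It gives a quadratic upper bound when the cost of a path is twice differentiable under shears. Bakhtin and Edidin \cite{BE} then treated a directed model in discrete time with a piecewise smooth cost, whose singular set has neighborhoods of polynomially small volume. They obtain a shape function of class $C^1$.

\paragraph{Motivation.} The Boolean model falls outside these results. Its cost is singular when two balls are tangent, even for smooth $N$, and the singular set of a general norm may be dense. Theorem \ref{t:main} shows that these singularities cause no loss at second order. The step from $C^1$ to $C^{1,1}$ is what gives Theorem \ref{t:curved}: a convex body can be both $C^1$ and strictly convex and still have zero curvature almost everywhere. The $1$-norm is of particular interest, since it is proposed in \cite{BGT} as the continuous counterpart of Bernoulli first-passage percolation on $\Z^d$.

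\subsection{Framework}

\paragraph{A related model.} Set
$$\phi(z)=\phi_\delta(z)=(N(z)-\delta)_+ .$$
This function is convex and Lipschitz. A \emph{chain} from $a$ to $b$ in a point configuration $\omega$ is a sequence $(a=x_0,x_1,\dots,x_n=b)$ whose \emph{vertices} $x_1,\dots,x_{n-1}$ are distinct points of $\omega$. Its \emph{steps} are the pairs $(x_{i-1},x_i)$, with increments $\Delta_i=x_i-x_{i-1}$. All steps but the first and the last are called \emph{interior}. The \emph{cost} of the chain is $\sum_i\phi(\Delta_i)$.

Let $S(b)$ be the least cost of a chain from $0$ to $b$ in $\Xi$. The polygonal line of a chain has time at most its cost plus $\delta$. Conversely, an excursion outside $\Sigma$ between the balls centered at $x$ and $y$ has length at least $\phi(y-x)$, and any two centers in one component of $\Sigma$ are joined by a chain of cost $0$. Hence $S(b)\le T(0,b)\le S(b)+\delta$, and
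$$\mu_\eps(x)=\lim_{s\to\infty}\E S(sx)/s .$$

\paragraph{Linear maps.} If $\det A=1$, then $A\Xi$ has the law of $\Xi$, and $A$ sends chains from $0$ to $b$ in $\Xi$ to chains from $0$ to $Ab$ in $A\Xi$. So if $(\Delta_i)$ are the increments of a chain realizing $S(b)$,
\begin{equation}\label{e:linear}
\E S(Ab)-\E S(b)\le\E\sum_i\big[\phi(A\Delta_i)-\phi(\Delta_i)\big].
\end{equation}

\subsection{Definitions}

\paragraph{Weights.} Chains of least cost need not be unique, and we need a rule to separate them. Give the points $y\in\Xi$ independent marks $U_y$, uniform on $(0,1)$, and give the endpoint $b$ the mark $0$. The \emph{weight} of a step $(x,y)$ is the pair
$$\big(\phi(y-x),\ U_y\one_{N(y-x)\ge\delta/4}\big).$$
The weight of a chain is the sum of the weights of its steps. Weights are compared in lexicographic order. Steps of $N$-length less than $\delta/4$ have weight $(0,0)$ and are called \emph{free}. Erasing the loops of a sequence with repeated points does not increase its weight, so we may use such sequences as competitors.

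\paragraph{Geodesics.} The endpoint $b$ being fixed, $W(\omega)$ denotes the least weight of a chain from $0$ to $b$ in the marked configuration $\omega$. A chain achieving it is a \emph{geodesic}. We let $\gamma=\gamma(b)$ be a measurably chosen geodesic of $\Xi$, with $\sharp\gamma$ vertices and $N$-length $N(\gamma)$. Its cost is $S(b)$. We will use the following observation:
\begin{equation}\label{e:pivot}
\text{if $W(\Xi)<W(\Xi\setminus\Lambda)$, then $\gamma$ has a vertex in $\Lambda$.}
\end{equation}

\subsection{Ideas of the proofs}

\paragraph{Theorem \ref{t:main}.} Applying \eqref{e:linear} to two opposite shears bounds a second difference of $\mu_\eps$ by a sum of second differences of $\phi$ along $\gamma$. The Hessian of $\phi$ is only a measure, so there is no bound step by step. We show instead that the increments of $\gamma$ have a \emph{bounded density} per unit length, with an exponential tail, uniformly in $b$. This density can be integrated against the Hessian of $\phi$.

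To bound the density, we add two points $x$ and $x+z$ to $\Xi$ and suppose that a geodesic uses the step between them. We then remove these points and fill their neighborhoods with Poisson points. This strictly improves the weight, and so forces the geodesic to pass nearby. The price of the modification does not depend on the exact value of $z$. Local modifications of this kind go back to van den Berg and Kesten \cite{vdBK}. The tail comes from the empty region around a long step, as in Howard and Newman \cite{HN}.

\paragraph{Theorem \ref{t:dilute}.} We prove an upper bound on the Hessian that is asymptotically exact. Since averages of the Hessian are determined by the function itself, this bound must be almost attained at most points. For the $p$-norms we replace shears by diagonal maps, a classical device for Hammersley's problem \cite{AD}. The only remaining singularity comes from nearly tangent balls. The modification above is too expensive to control these when $\eps$ is small. We use a second one, which slides a few balls along the geodesic and adds no point.

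\subsection{Organization of the paper}

Section \ref{s:basic} collects basic estimates on geodesics. Section \ref{s:fixed} proves Theorems \ref{t:main} and \ref{t:curved}, and Section \ref{s:small} proves Theorem \ref{t:dilute}. Two proofs that follow standard lines are in the Appendix.

\subsection{Notations}

For a set $D$, $|D|$ is its Lebesgue measure. The constants $c,C>0$ may change from line to line and never depend on $b$. They may depend on $\eps$ in Section \ref{s:fixed}, except in the statement of Lemma \ref{l:modif}, and do not depend on it in Section \ref{s:small}. We always assume $N(b)\ge1$. We use the multivariate Mecke equation and the Harris inequality for Poisson processes \cite[Theorems 4.4 and 20.4]{LP}. Points added to $\Xi$ carry independent uniform marks.

\section{Existence and basic properties of the geodesics}\label{s:basic}

Let $M_s$ be the largest number of steps of a chain in $\Xi$ that starts at $0$ and has cost at most $s$.

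\begin{lemma}\label{l:count}
Suppose that $\mu_\eps$ is a norm. Almost surely, for each $s$, the chains from $0$ of cost at most $s$ all lie in a bounded set. Moreover $\E[M_s^3]^{1/3}\le C(s+1)$.
\end{lemma}

The proof is in Appendix A. It follows that geodesics exist. Since $S(b)\le N(b)$ and $N\le\phi+\delta$,
\begin{equation}\label{e:count}
\E\,\sharp\gamma\le CN(b),\qquad \E N(\gamma)\le\E S(b)+C\delta N(b),\qquad \E[N(\gamma)^3]^{1/3}\le CN(b).
\end{equation}
Fix a value $\delta_0\le1$ of $\delta$ for which the time constant is a norm. As $\phi_\delta\ge\phi_{\delta_0}$ for $\delta\le\delta_0$, the constants in Lemma \ref{l:count} and \eqref{e:count} are uniform over $\delta\le\delta_0$.

The next lemma, proved in Appendix B, says that few vertices of $\gamma$ have close neighbors when $\delta$ is small.

\begin{lemma}\label{l:cluster}
Fix $R>0$ and integers $a\ge0$ and $K\ge2$. Let $Y(m)$ be the number of points of $\Xi$ in $B(m,R\delta)$. There is $C=C(N,R,a,K)$ such that for $\delta\le\delta_0$,
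$$\E\sum_{m\text{ vertex of }\gamma}Y(m)^a\,\one_{Y(m)\ge K}\le C\delta^{K-1}N(b).$$
\end{lemma}

Finally, long steps require empty space. If $N(y-x)\ge4\delta$, put $e=(y-x)/N(y-x)$ and let $D(x,y)$ be the set of points within $N$-distance $\delta/4$ of the segment $[x+2\delta e,\,y-2\delta e]$. Otherwise let $D(x,y)=\emptyset$. In both cases $|D(x,y)|\ge c\delta^{d-1}(N(y-x)-4\delta)$.

\begin{lemma}\label{l:empty}
If $(x,y)$ is a step of a geodesic of $\omega$, then $\omega\cap D(x,y)=\emptyset$. The first and last steps of $\gamma$ have expected lengths bounded uniformly in $b$.
\end{lemma}

\begin{proof}
A point $m\in D(x,y)$ is at distance more than $\delta$ from both $x$ and $y$, and $N(m-x)+N(y-m)\le N(y-x)+\delta/2$. Passing through $m$ would lower the cost by at least $\delta/2$. By the Mecke equation, the expected length of the first step is therefore at most
$$\int N(y)e^{-|D(0,y)|}dy+N(b)e^{-|D(0,b)|},$$
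which is bounded. The last step is treated in the same way.
\end{proof}

\section{Study of $\mu_\eps$ for fixed $\eps$}\label{s:fixed}

Throughout this section $\mu_\eps$ is a norm.

\subsection{The law of the steps of a geodesic}

Let $\mathcal E(x,y)$ be the event that some geodesic of $\Xi\cup\{x,y\}$ has the step $(x,y)$. Let $\Lambda(x,y)$ be the set of points within $N$-distance $4\delta$ of the segment $[x,y]$.

\begin{lemma}\label{l:modif}
There are $c>0$ and an integer $J$, depending only on $N$, with the following property. If $N(y-x)\ge\delta/2$ and $\mathcal H$ is an increasing event of $\Xi$, then
$$\P\big(\mathcal E(x,y)\cap\mathcal H\big)\le\frac{e^{-|D(x,y)|}}{(1-e^{-c\delta^d})^J}\ \P\big(\{\gamma\text{ has a vertex in }\Lambda(x,y)\}\cap\mathcal H\big).$$
\end{lemma}

\begin{proof}
Write $D=D(x,y)$ and $\Lambda=\Lambda(x,y)$. Tile $\R^d$ by closed cubes of $N$-diameter $\delta/10$, and keep those that meet $B(x,3\delta)\cup B(y,3\delta)$. There are at most $J$ of them, and they lie in $\Lambda$. Consider the events
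\begin{align*}
\mathcal A&=\{\text{each kept cube contains a point of }\Xi\},\\
\mathcal F&=\{\text{some chain from $0$ to $b$ in $\Xi\cup\{x,y\}$ has the step $(x,y)$ and weight}\le W(\Xi\setminus\Lambda)\}.
\end{align*}
By Lemma \ref{l:empty}, $\mathcal E(x,y)\subset\mathcal F\cap\{\Xi\cap D=\emptyset\}$.

Condition on $\Xi\setminus\Lambda$ and on the marks of $x$ and $y$. As events of the marked process $\Xi\cap\Lambda$, $\mathcal F\cap\mathcal H$ and $\mathcal A$ are increasing, while $\{\Xi\cap D=\emptyset\}$ is decreasing. Two applications of the Harris inequality give
$$\P(\mathcal E(x,y)\cap\mathcal H)\le e^{-|D|}\,\P(\mathcal F\cap\mathcal H)\le\frac{e^{-|D|}}{\P(\mathcal A)}\,\P(\mathcal F\cap\mathcal A\cap\mathcal H).$$
We have $\P(\mathcal A)\ge(1-e^{-c\delta^d})^J$. By \eqref{e:pivot}, it remains to show that $W(\Xi)<W(\Xi\setminus\Lambda)$ on $\mathcal F\cap\mathcal A$.

Take a chain as in $\mathcal F$, with consecutive points $x^-,x,y,y^+$. Choose a point of $\Xi$ in each kept cube and call these points \emph{relays}. Relays in touching cubes are at distance at most $\delta/5$. So the relays of the cubes meeting $B(x,3\delta)$ are connected to each other by free steps, and the same holds for $y$. We replace the three steps from $x^-$ to $y^+$ as follows.
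\begin{itemize}
\item If $N(x^--x)\le3\delta$, join $x^-$ to the relay of its own cube by a free step. Otherwise, join $x^-$ to a relay within $\delta/10$ of the point of $[x,x^-]$ at distance $\delta$ from $x$. In the second case the cost of the step strictly decreases.
\item Treat the step $(y,y^+)$ in the same way.
\item If $N(y-x)\le3\delta$, the two families of relays share a point and no step is needed. Otherwise, step from a relay within $\delta/10$ of the point of $[x,y]$ at distance $\delta$ from $x$ to a relay within $\delta/10$ of $y$. This step has cost strictly less than $\phi(y-x)$.
\end{itemize}
Completing with free steps, we get a sequence from $0$ to $b$ in $\Xi$. If one of the three old steps was longer than $3\delta$, the cost has strictly decreased. If not, all three have been replaced by free steps, while the old step $(x,y)$ had second coordinate $U_y>0$. In both cases the weight has strictly decreased, so $W(\Xi)<W(\Xi\setminus\Lambda)$.
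\end{proof}

\begin{prop}\label{p:density}
For every measurable $f\ge0$ that vanishes on $\{N<\delta/2\}$,
$$\E\sum_{\text{interior steps of }\gamma}f(\Delta_i)\le CN(b)\int_{\R^d}f(z)\,e^{-c|z|}\,dz .$$
\end{prop}

\begin{proof}
By the Mecke equation, the left side is at most $\iint f(z)\,\P(\mathcal E(x,x+z))\,dx\,dz$. For a given point $m$, the set of $x$ such that $m\in\Lambda(x,x+z)$ has volume $|\Lambda(0,z)|\le C(1+|z|)$. Lemma \ref{l:modif}, with $\mathcal H$ the sure event, and \eqref{e:count} give for $N(z)\ge\delta/2$
\[\int\P(\mathcal E(x,x+z))\,dx\le Ce^{-|D(0,z)|}(1+|z|)\,\E\,\sharp\gamma\le Ce^{-c|z|}N(b).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Let $u,v$ be orthonormal, and let $A_hz=z+h(u\cdot z)v$, so that $\det A_h=1$. Put
$$f_h(z)=\phi(A_hz)+\phi(A_{-h}z)-2\phi(z).$$
Then $0\le f_h(z)\le C|h||z|$, because $\phi$ is convex and Lipschitz. There is $h_0\in(0,1)$, depending only on $N$, such that $N(A_{\pm h}z)\le2N(z)$ for $|h|\le h_0$. For such $h$, the function $f_h$ vanishes on $\{N<\delta/2\}$.

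Apply \eqref{e:linear} to $A_h$ and $A_{-h}$ with $b=su$. Use Proposition \ref{p:density} for the interior steps and Lemma \ref{l:empty} for the other two. Dividing by $s$ and letting $s\to\infty$, we get
$$\mu_\eps(u+hv)+\mu_\eps(u-hv)-2\mu_\eps(u)\le C\int f_h(z)\,e^{-c|z|}\,dz .$$
A convex $L$-Lipschitz function $\psi$ on $\R$ satisfies
$$\int_\R\big[\psi(t+a)+\psi(t-a)-2\psi(t)\big]dt=a^2\big(\psi'(+\infty)-\psi'(-\infty)\big)\le2La^2 .$$
Write $z=z'+tv$ with $z'\perp v$, and note that $u\cdot z=u\cdot z'$ does not depend on $t$. Taking $\psi(t)=\phi(z'+tv)$ and $a=h\,u\cdot z'$ yields
$$\int f_h(z)\,e^{-c|z|}\,dz\le2N(v)h^2\int_{v^\perp}|z'|^2e^{-c|z'|}dz'\le Ch^2 .$$
We have shown that, uniformly in $u\in\Sp$,
\begin{equation}\label{e:second}
\mu_\eps(u+w)+\mu_\eps(u-w)-2\mu_\eps(u)\le C|w|^2\qquad\text{for }w\perp u,\ |w|\le h_0 .
\end{equation}

The rest is convexity. Let $q$ be a subgradient of $\mu_\eps$ at $u$, and set $r(x)=\mu_\eps(x)-q\cdot x$. The function $r$ is nonnegative and positively homogeneous, and $r(u)=0$. By \eqref{e:second}, $r(u+w)\le C|w|^2$. If $|y|\le h_0/2$, then $u+y=(1+u\cdot y)(u+w)$ with $w\perp u$ and $|w|\le2|y|$, so $r(u+y)\le C|y|^2$. For larger $y$ the same bound follows from $r(u+y)\le2N(y)$. Hence $q=\nabla\mu_\eps(u)$, and \eqref{e:main} follows by homogeneity.

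Now let $u'\in\Sp$ and $q'=\nabla\mu_\eps(u')$. Since $(q'-q)\cdot u'=r(u')\ge0$, for every $y$ we have
$$(q'-q)\cdot y\le(q'-q)\cdot(u'+y)\le r(u'+y)\le C|u'-u+y|^2 .$$
Choosing $y$ in the direction of $q'-q$ with $|y|=|u'-u|$ gives $|q'-q|\le4C|u'-u|$. The gradient is thus Lipschitz on $\Sp$. It is $0$-homogeneous and does not vanish, so $\{\mu_\eps=1\}$ is of class $C^{1,1}$.\qed

\subsection{Proof of Theorem \ref{t:curved}}

The map $\nu=\nabla\mu_\eps/|\nabla\mu_\eps|$ sends $u\in\Sp$ to the outer normal of $\mathcal B_\eps$ at $u/\mu_\eps(u)$. It is onto $\Sp$ because $\mathcal B_\eps$ is compact, and it is Lipschitz by Theorem \ref{t:main}.

By Rademacher's theorem and homogeneity, $\nabla\mu_\eps$ is differentiable at almost every $u\in\Sp$. The exceptional set has a null image under the Lipschitz map $\nu$. At the other points, $\nabla^2\mu_\eps(u)$ is symmetric and nonnegative, and has $u$ in its kernel. If its rank is less than $d-1$, the Jacobian of $\nu$ vanishes at $u$. By the area formula, such points also have a null image.

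Therefore $\nu(\mathcal G_\eps)$ has full measure. Since $\nu$ is Lipschitz, $\mathcal G_\eps$ has positive measure. For $u\in\mathcal G_\eps$ the Hessian is positive definite on $u^\perp$, and the last assertion is Taylor's formula.\qed

\section{Study of $\nabla^2\mu_\eps$ for small $\eps$}\label{s:small}

From now on $\delta\le\delta_0$, and constants do not depend on $\delta$.

\subsection{Nearly tangent balls}

For $t\in(0,1/2]$, call a step \emph{$t$-tangent} if its increment satisfies $|N(\Delta)-\delta|\le t\delta$. The following estimate holds for every norm.

\begin{prop}\label{p:tangent}
The expected number of $t$-tangent steps of $\gamma$ is at most $Ct\delta N(b)+C$.
\end{prop}

\begin{proof}
Let $J$ be as in Lemma \ref{l:modif}, and put $K=dJ+2$ and $R=10K+4$. Consider an interior $t$-tangent step $(x,y_1)$, and let $y_2,y_3,\dots$ be the points that follow on $\gamma$. The step has \emph{type} $j\in\{1,\dots,K\}$ if $(y_j,y_{j+1})$ is the first later step of length more than $10\delta$.

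\medskip\noindent\emph{Step 1: steps without a type.} For such a step, either $x\in B(b,R\delta)$, or $y_2,\dots,y_{K+1}$ are points of $\Xi$ in $B(x,R\delta)$. The first case contributes at most $C$ in expectation.

For the second, use the Mecke equation and Lemma \ref{l:modif}, with $\mathcal H$ the event that $B(x,R\delta)$ contains at least $K$ points of $\Xi$. The increment $y_1-x$ ranges over a set of volume at most $Ct\delta^d$, and $\Lambda(x,y_1)\subset B(x,6\delta)$. So this case contributes at most
$$Ct\delta^d\cdot\delta^{-dJ}\cdot\delta^d\ \E\,\mathrm{card}\{\text{vertices $m$ of }\gamma:\ B(m,(R+6)\delta)\text{ contains at least $K$ points of }\Xi\}.$$
By Lemma \ref{l:cluster} and the choice of $K$, this is at most $Ct\delta N(b)$.

\medskip\noindent\emph{Step 2: reduction to a volume comparison.} Fix $j\le K$. Write $y_i=y+\zeta_i$, where $\zeta_1=0$ and $N(\zeta_{i+1}-\zeta_i)\le10\delta$ for $i<j$. Fix the marked process $\Xi$, a point $x\in\Xi$, the shape $\zeta$ and the marks of $y_1,\dots,y_j$. Set $\Xi_y=\Xi\cup\{y_1,\dots,y_j\}$, and define
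\begin{align*}
V&=\{y:\ W(\Xi_y)<W(\Xi),\text{ and some geodesic of $\Xi_y$ visits $x,y_1,\dots,y_j$ consecutively,}\\
&\hspace{3.2em}\text{with $(x,y_1)$ a $t$-tangent step of type }j\},\\
V'&=\{y\in B(x,4\delta):\ W(\Xi_y)<W(\Xi)\}.
\end{align*}
In the definition of $V$, the inequality $W(\Xi_y)<W(\Xi)$ is almost surely implied by the other condition. Indeed $W(\Xi_y)\le W(\Xi)$ always holds, and the weight of a chain with the step $(x,y_1)$ contains the mark $U_{y_1}$. Equality can therefore occur for only countably many values of this mark.

By the Mecke equation, the expected number of $t$-tangent steps of type $j$ is at most
$$\E\sum_{x\in\Xi}\int|V|\,d\zeta .$$
By the same equation, the corresponding expression with $V'$ is the expected number of certain tuples $(x,y_1,\dots,y_j)$ of distinct points of $\Xi$. Each such tuple has diameter at most $R\delta$, and by \eqref{e:pivot} one of its $y_i$ is a vertex of $\gamma$. Lemma \ref{l:cluster} gives
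$$\E\sum_{x\in\Xi}\int|V'|\,d\zeta\le j\,\E\sum_{m\text{ vertex of }\gamma}Y(m)^j\one_{Y(m)\ge2}\le C\delta N(b).$$
It now suffices to prove the deterministic inequality
\begin{equation}\label{e:volume}
|V|\le Ct\,|V'| .
\end{equation}

\medskip\noindent\emph{Step 3: a star-shaped set.} A \emph{frame} $\pi$ consists of a chain in $\Xi$ from $0$ to $x$, and a chain in $\Xi$ from some $w\in\Xi\cup\{b\}$ to $b$. The second chain may be reduced to the point $b$. We require that both chains have cost at most $S(b)$, and that $a_\pi:=w-\zeta_j$ satisfies $N(a_\pi-x)\ge8\delta$. By Lemma \ref{l:count}, applied at $0$ and at $b$, there are finitely many frames.

Inserting $y_1,\dots,y_j$ between the two chains of a frame gives a sequence from $0$ to $b$ in $\Xi_y$. When $\delta\le N(y-x)\le4\delta$, its weight has the form
$$\sigma_\pi(y)=\big(\alpha_\pi+N(y-x)+N(a_\pi-y),\ \beta_\pi\big),$$
where $\alpha_\pi$ and $\beta_\pi$ do not depend on $y$. We define $\sigma_\pi$ by this formula on all of $B(x,4\delta)$. When $\delta/2\le N(y-x)\le\delta$, the true weight is at least $\sigma_\pi(y)$, because $\phi\ge N-\delta$. Let
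$$\widehat V=\{y\in B(x,4\delta):\ \sigma_\pi(y)<W(\Xi)\text{ for some frame }\pi\}.$$
The geodesic in the definition of $V$ provides a frame, since $N(a_\pi-x)\ge10\delta-2\delta$. Hence
\begin{equation}\label{e:incl}
V\subset\widehat V\cap\{y:|N(y-x)-\delta|\le t\delta\}\qquad\text{and}\qquad\widehat V\setminus B(x,\delta)\subset V' .
\end{equation}
Moving $y$ straight towards $x$ does not increase $N(y-x)+N(a_\pi-y)$. So $\widehat V$ is star-shaped with respect to $x$. In polar coordinates for $N$ around $x$, this gives
\begin{equation}\label{e:star}
|V|\le\frac{(1+t)^d-(1-t)^d}{(1-t)^d}\,|\widehat V\cap B(x,\delta)|\le Ct\,|\widehat V\cap B(x,\delta)| .
\end{equation}

\medskip\noindent\emph{Step 4: sliding.} We may assume that there is a frame. Let $\pi(y)$ be the frame that minimizes $\sigma_\pi(y)$, with ties broken by a fixed enumeration. For $y\in B(x,\delta)$ define
$$\Psi(y)=y+3\delta\,\frac{a-y}{N(a-y)},\qquad a=a_{\pi(y)} .$$
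Here $N(a-y)\ge7\delta$. From $y$ to $\Psi(y)$, the distance to $a$ decreases by exactly $3\delta$, and the distance to any other $a_\pi$ decreases by at most $3\delta$. The term $N(y-x)$ is common to all frames. Therefore $\pi(\Psi(y))=\pi(y)$.

On each set $\{\pi(\cdot)=\pi\}$, the map $\Psi$ acts in polar coordinates around $a_\pi$ by $\rho\mapsto\rho-3\delta$. There it is injective, and it multiplies volumes by at least $(4/7)^{d-1}$. The images of different such sets are disjoint, because $\pi(\Psi(y))=\pi(y)$.

Finally, $\sigma_{\pi(y)}(\Psi(y))\le\sigma_{\pi(y)}(y)$ and $2\delta\le N(\Psi(y)-x)\le4\delta$. By \eqref{e:incl}, $\Psi$ maps $\widehat V\cap B(x,\delta)$ into $V'$. Thus $|\widehat V\cap B(x,\delta)|\le(7/4)^{d-1}|V'|$. Together with \eqref{e:star}, this proves \eqref{e:volume}.
\end{proof}

\subsection{Upper bound on the Hessian}

We use a group of maps $A_h$ of determinant $1$, indexed by a hyperplane $H$ of $\R^d$, and a base point $u_0$.
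\begin{itemize}
\item In case (i), take any $u_0\in\Sp$, $H=u_0^\perp$ and $A_hz=z+(u_0\cdot z)h$.
\item In cases (ii) and (iii), take $u_0=(1,\dots,1)$, $H=u_0^\perp$ and $A_h=\mathrm{diag}(e^{h_1},\dots,e^{h_d})$.
\end{itemize}
In all cases $A_{h+h'}=A_hA_{h'}$. The map $(\lambda,h)\mapsto\lambda A_hu_0$ is a smooth diffeomorphism from $(0,\infty)\times H$ onto an open cone $O$, which is a half-space or the positive orthant. By varying $u_0$ in case (i), and by symmetry in the other cases, it suffices to prove convergence in $L^1_{\rm loc}(O)$.

For $\theta\ne0$, the function $h\mapsto N(A_h\theta)$ is convex and $C^2$, with second derivatives jointly continuous in $(h,\theta)$. For the $p$-norms this is read from the formula $(\sum_ie^{ph_i}|\theta_i|^p)^{1/p}$, and it holds even when some coordinates of $\theta$ vanish. Let $Q_\theta$ be the Hessian of this function at $h=0$.

For $u\in O$, let $(\Delta_i)$ be the increments of $\gamma(su)$. Let $m_{\eps,u}$ be a subsequential weak limit, as $s\to\infty$, of the measures on $\{N=1\}$ given by
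$$\frac1s\,\E\sum_iN(\Delta_i)\,\mathrm{Dirac}_{\Delta_i/N(\Delta_i)} .$$
Its total mass $\ell_\eps(u)$ is controlled by \eqref{e:count}, and we have
\begin{equation}\label{e:mass}
\int\theta\,m_{\eps,u}(d\theta)=u,\qquad N(u)\le\ell_\eps(u)\le\mu_\eps(u)+C\delta N(u).
\end{equation}
In particular $(1-C\delta)N\le\mu_\eps\le N$. Set $F_\eps(h)=\mu_\eps(A_hu_0)$ and $F_0(h)=N(A_hu_0)$. Note that $\nabla^2F_0(h)=Q_{A_hu_0}$.

\begin{prop}\label{p:hess}
For almost every $h\in H$, with $u=A_hu_0$,
$$\nabla^2F_\eps(h)\le\int Q_\theta\,m_{\eps,u}(d\theta)+C\delta^2N(u)\,\mathrm{Id}.$$
\end{prop}

\begin{proof}
For small $k\in H$ we have $|N(A_{\pm k}z)-N(z)|\le C_1|k|N(z)$. Put $t=2C_1|k|$. If $|N(z)-\delta|>t\delta$, then $N(z)$, $N(A_kz)$ and $N(A_{-k}z)$ lie on the same side of $\delta$. Since the second difference of $k\mapsto N(A_kz)$ is nonnegative, for every $z$ we get
$$\phi(A_kz)+\phi(A_{-k}z)-2\phi(z)\le N(A_kz)+N(A_{-k}z)-2N(z)+C|k|\delta\,\one_{|N(z)-\delta|\le t\delta}.$$
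Sum this over $\gamma(su)$, and use \eqref{e:linear} and Proposition \ref{p:tangent}. Dividing by $s$ and passing to the limit,
$$F_\eps(h+k)+F_\eps(h-k)-2F_\eps(h)\le\int\big[N(A_k\theta)+N(A_{-k}\theta)-2N(\theta)\big]m_{\eps,u}(d\theta)+C\delta^2|k|^2N(u).$$
At any point where $F_\eps$ is twice differentiable, we conclude by letting $k\to0$ along a fixed direction.
\end{proof}

\subsection{Strictly convex norms}

Consider cases (i) and (ii). Let $\eps_n\to0$ and $u_n\to u\in O$. By \eqref{e:mass}, any weak limit of $m_{\eps_n,u_n}$ has mass $N(u)$ and first moment $u$. By strict convexity, it is the mass $N(u)$ placed at $u/N(u)$. Since $Q_\theta$ is continuous and $1$-homogeneous in $\theta$, we get $\int Q_\theta\,m_{\eps,u}(d\theta)\to Q_u$ locally uniformly in $u$.

Set $g_\eps=N-\mu_\eps$. Convex functions that converge pointwise to a $C^1$ function converge locally uniformly, together with their gradients. With Proposition \ref{p:hess}, this gives
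\begin{equation}\label{e:goal}
g_\eps\to0\ \text{ in }C^1_{\rm loc}(O),\qquad\nabla_h^2\big[g_\eps(A_hu_0)\big]\ge-o(1)\,\mathrm{Id}\quad\text{a.e., locally uniformly in }h .
\end{equation}

\subsection{$1$-norm}

We now establish \eqref{e:goal} in case (iii), for a different function $g_\eps$. By \cite[Theorem 2]{BGT}, for each $u\in O$ the limit
\begin{equation}\label{e:BGT}
\kappa(u)=\lim_{\eps\to0}\eps^{-1/d}\big(\|u\|_1-\mu_\eps(u)\big)
\end{equation}
exists in $(0,\infty)$. The functions on the right are concave on $O$, so the convergence is locally uniform.

We first show that geodesics hardly backtrack. For every $z$,
$$N(z)\le2\phi_\delta(z)-\phi_{2\delta}(z)+2\delta\,\one_{N(z)<2\delta}.$$
By Lemma \ref{l:cluster}, for each fixed $R$, the geodesic $\gamma(su)$ has on average at most $C\delta sN(u)+2$ steps shorter than $R\delta$. It is also a competitor for the cost $\phi_{2\delta}$. Summing over its steps and using \eqref{e:BGT}, we obtain
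$$\ell_\eps(u)\le2\mu_\eps(u)-\mu_{2^d\eps}(u)+C\delta^2N(u)=\|u\|_1+o(\delta),$$
locally uniformly in $u$. The numbers $v_i=\int|\theta_i|\,m_{\eps,u}(d\theta)$ satisfy $v_i\ge u_i$ and sum to $\ell_\eps(u)$. Hence
\begin{equation}\label{e:back}
v_i=u_i+o(\delta),\qquad i=1,\dots,d .
\end{equation}

Next we identify $\kappa$. Fix $h\in H$. Since $\phi=N-\delta+(\delta-N)_+$,
$$\phi(A_hz)-\phi(z)\le N(A_hz)-N(z)+\delta\,\one_{N(z)\le e^{|h|}\delta}.$$
By \eqref{e:linear}, the bound on short steps and \eqref{e:back},
$$\mu_\eps(A_hu)-\mu_\eps(u)\le\sum_i(e^{h_i}-1)v_i+O(\delta^2)=\|A_hu\|_1-\|u\|_1+o(\delta).$$
Thus $\kappa(A_hu)\ge\kappa(u)$, and equality follows on replacing $h$ by $-h$. By homogeneity,
$$\kappa(u)=c_d\,(u_1\cdots u_d)^{1/d},\qquad c_d=\kappa(1,\dots,1)\in(0,\infty).$$

Finally, $Q_\theta(k,k)=\sum_i|\theta_i|k_i^2$. So Proposition \ref{p:hess} and \eqref{e:back} give $\nabla^2F_\eps\le\nabla^2F_0+o(\delta)\,\mathrm{Id}$, locally uniformly. Set
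$$g_\eps=\delta^{-1}(N-\mu_\eps)-\kappa .$$
The first half of \eqref{e:goal} holds because the concave functions $\delta^{-1}(N-\mu_\eps)$ converge to the smooth function $\kappa$. The second half holds because $\kappa(A_hu_0)$ does not depend on $h$.

\subsection{Proof of Theorem \ref{t:dilute}}

Let $G_\eps(h)=g_\eps(A_hu_0)$. By Theorem \ref{t:main}, $G_\eps$ is locally $C^{1,1}$, so its distributional Hessian is its almost everywhere Hessian. Let $\chi\ge0$ be smooth and compactly supported in $H$. By \eqref{e:goal}, there are numbers $\eta_\eps\to0$ such that $\nabla^2G_\eps+\eta_\eps\mathrm{Id}\ge0$ almost everywhere on the support of $\chi$. The norm of a nonnegative matrix is at most its trace, so
$$\int\chi\,\big\|\nabla^2G_\eps+\eta_\eps\mathrm{Id}\big\|\le\int G_\eps\,\mathrm{tr}\,\nabla^2\chi+(d-1)\eta_\eps\int\chi\longrightarrow0 .$$
Hence $\nabla^2G_\eps\to0$ in $L^1_{\rm loc}(H)$. Since $g_\eps(\lambda A_hu_0)=\lambda G_\eps(h)$ and $g_\eps\to0$ in $C^1_{\rm loc}(O)$, the chain rule gives $\nabla^2g_\eps\to0$ in $L^1_{\rm loc}(O)$. This proves (i), (ii) and (iii).

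In cases (ii) and (iii), the limiting matrices have rank $d-1$ on $\Omega$. The condition that the rank be at least $d-1$ is open, and $\nabla^2\mu_\eps$ never has rank $d$. Convergence in measure and homogeneity then show that the measure of $\Sp\setminus\mathcal G_\eps$ tends to $0$. The same argument applies in case (i) under the stated rank assumption.\qed

\section*{Appendix}

\subsection*{A: Proof of Lemma \ref{l:count}}

This is a renormalization argument in the manner of \cite{Kes,GT}. For $L>0$ and $i\in\Z^d$, let $P_i=L(i+[0,1)^d)$, and let $P_i^+$ be the union of $P_i$ and its $3^d-1$ neighbors. Call $i$ \emph{slow} if $T(P_i,\partial P_i^+)\ge1$. For large $L$, these events are independent for sites at mutual sup-distance at least $5$.

The functions $(a,a')\mapsto T(La,La')/L$ are uniformly Lipschitz and converge pointwise in probability to $\mu_\eps(a'-a)$. They therefore converge uniformly on compact sets, in probability. Since $\mu_\eps$ is a norm, the probability $q$ that a site is not slow tends to $0$ as $L\to\infty$.

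An \emph{animal} is a subset of $\Z^d$ that contains $0$ and is connected for sup-distance $1$. There are at most $C_0^n$ animals of size $n$. The probability that one of them has at least $n/2$ sites that are not slow is at most $(2C_0)^nq^{n/(2\cdot9^d)}$. We fix $L$ so that this is at most $e^{-n}$. By a Chernoff bound, there is then $C_2$ such that, with probability at least $1-e^{-n}$, the cubes of every animal of size at most $n$ contain at most $C_2n$ points of $\Xi$.

Consider a chain from $0$ of cost at most $s$. Its polygonal line has time at most $s+\delta$, and the cubes it visits form an animal, of size $n$ say. If $n>3^d$, the line leaves $P_i^+$ for each visited site $i$. It thus spends time at least $1$ in the closure of $P_i^+$ whenever $i$ is slow. A point belongs to at most $4^d$ such closures, so the animal has at most $4^d(s+\delta)$ slow sites.

Consequently, for $n>3^d+2\cdot4^d(s+\delta)$, some such chain visits exactly $n$ cubes with probability at most $e^{-n}$. The first assertion follows from the Borel--Cantelli lemma. For the same $n$ we get $\P(M_s>C_2n+1)\le2e^{-n}$, which gives the second.\qed

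\subsection*{B: Proof of Lemma \ref{l:cluster}}

We use a first-moment bound for greedy paths, as in \cite{GM,BGT}. For $k\ge2$, let $\Gamma_k$ be the supremum of
$$n\Big/\sum_{i=1}^nN(m_i-m_{i-1}),\qquad m_0=0,$$
over all $n\ge1$ and all $m_1,\dots,m_n\in\Xi$ at mutual distances greater than $2R\delta$ with $Y(m_i)\ge k$. Let $q_k$ be the probability that $B(0,R\delta)$ contains at least $k-1$ points of $\Xi$. Then $q_k\le(C\delta^d)^{k-1}/(k-1)!$.

The balls $B(m_i,R\delta)$ are disjoint. The Mecke equation and the bound $\one_{r<n/\lambda}\le e^{n-\lambda r}$ give, for $\lambda>0$,
$$\P(\Gamma_k>\lambda)\le\sum_{n\ge1}\Big(e\,q_k\int e^{-\lambda N(z)}dz\Big)^n=\sum_{n\ge1}\big(Cq_k\lambda^{-d}\big)^n .$$
So $\P(\Gamma_k>\lambda)\le2Cq_k\lambda^{-d}$. As $d>3/2$, it follows that $\E[\Gamma_k^{3/2}]^{2/3}\le Cq_k^{1/d}$.

Let $n_k$ be the number of vertices $m$ of $\gamma$ with $Y(m)=k$. Among them, at least $n_k/k$ can be chosen at mutual distances greater than $R\delta$. By a packing argument, at least $5^{-d}n_k/k$ can be chosen at mutual distances greater than $2R\delta$. Listing these in their order along $\gamma$ shows that $n_k\le5^dk\,\Gamma_kN(\gamma)$. H\"older's inequality and \eqref{e:count} yield
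\[\E\sum_{k\ge K}k^an_k\le CN(b)\sum_{k\ge K}k^{a+1}\,\frac{(C\delta)^{k-1}}{((k-1)!)^{1/d}}\le C\delta^{K-1}N(b).\]
This is the claimed bound.\qed

\end{document}
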